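\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{shh}{Stable Homotopy Hypothesis}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\N}{\mathbb N}
\newcommand{\bF}{\mathbb F}
\newcommand{\bI}{\mathbb I}
\newcommand{\bD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\Gl}{\mathrm{Glob}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\sSet}{\mathrm{sSet}}
\newcommand{\Mon}{\mathrm{CMon}}
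\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cosk}{\operatorname{cosk}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pd}{\partial}

\title{The stable homotopy hypothesis in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that fully algebraic Picard $n$-categories have the same homotopy
theory as stable $n$-types for every $n\le\infty$, and that for finite $n$
they can be defined by finitely many operations and axioms.
\end{abstract}

\maketitle

\section{Introduction}

Grothendieck predicted that weak $n$-groupoids, defined by operations and
equations on a globular set, model homotopy $n$-types. This paper concerns
the stable form of that prediction. Its topological objects are the
\emph{stable $n$-types}, spectra whose homotopy groups vanish outside
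degrees $0,\dots,n$. Its algebraic objects are the \emph{Picard
$n$-categories}, symmetric monoidal weak $n$-groupoids in which every object
has a tensor inverse. Gurski, Johnson and Osorno \cite{GJO} pose the
following conjecture.

\begin{shh}
The category $\Pic^n$ of Picard $n$-categories, relative to categorical
equivalences, has the same homotopy theory as the category $\Sp_0^n$ of
stable $n$-types, relative to stable equivalences.
\end{shh}

The case $n=0$ is a statement about abelian groups, the case $n=1$ is
treated in \cite{JO}, and the case $n=2$ is the main theorem of \cite{GJO}.
Moser, Ozornova, Paoli, Sarazola and Verdugo \cite{MOPSV} proved a version
for all finite $n$ using $\Gamma$-objects in Tamsamani $n$-groupoids. In
that model, composites and tensor products are encoded by Segal conditions
and are not operations. The question of \cite{GJO} is about fully algebraic
structures. The authors of \cite{MOPSV} single out definitions by finitely
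many data and axioms, and regard these as out of reach in higher dimensions.

Our main result, Theorem~\ref{thm:main}, is the Stable Homotopy Hypothesis
for all $0\le n\le\infty$ in a fully algebraic form. Our Picard
$n$-categories are globular sets with operations whose inputs are finite
lists of pasting diagrams. Operations are adjoined freely until any two
parallel composites that use each diagram exactly once are joined by a cell,
and in dimension $n$ such composites are required to be equal. We call a
choice of such operations a \emph{symmetric coherator}. The theorem holds
for every symmetric coherator. We also show that there is one with finitely
many operations in each dimension (Theorem~\ref{thm:finite}). Thus, for each
finite $n$, stable $n$-types are modeled by $n$-globular sets with finitely
many operations and axioms, of the same kind as those of a symmetric
monoidal bicategory. For $n=2$, the forgetful functor to Picard bicategories
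is an equivalence of homotopy theories (Proposition~\ref{prop:dim2}).

As in Grothendieck's definition, inverses of cells of positive dimension are
part of the structure. As in \cite{GJO}, invertibility of objects is a
property and morphisms are strict. The finite list of axioms comes from a
compactness argument and is not explicit. We do not construct higher
analogues of the semi-strict models used in \cite{GJO}.

\subsection{Stabilization and the unstable hypothesis}

For $k\ge n+2$ we prove that the following four homotopy theories are
equivalent:
\begin{enumerate}
\item pointed $(k-1)$-connected $(n+k)$-types;
\item pointed Grothendieck $(n+k)$-groupoids with a single cell in each
dimension below $k$;
\item stable $n$-types; and
\item Picard $n$-categories.
\end{enumerate}
For $n=2$ and $k=4$ this is the conjectural square in
\cite[Section~1.1]{GJO}, with base points made explicit. The equivalence of
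(ii) and (iv) is the Baez--Dolan Stabilization Hypothesis \cite{BD} for
fully algebraic groupoids; see Theorem~\ref{thm:stab}. For homotopical
models of higher categories, stabilization theorems appear in
\cite{Sim,GH,Bat}.

Our work depends on recent progress in the unstable case. Henry \cite{Hen}
reduced Grothendieck's hypothesis to a conjecture about pushouts, and Henry
and Lanari \cite{HL} proved the hypothesis in dimension~$3$. The preprint
\cite{OAI} proves Henry's conjecture, and with it the hypothesis for
$\infty$-groupoids. Section~\ref{sec:exp} adapts the strategy of \cite{OAI}
to symmetric monoidal structures. We give the whole argument, so our results
do not rest on that preprint. Taylor \cite{Tay} has proposed a different
definition of globular Picard $\infty$-groupoids, whose semi-model structure
is conditional on a further pushout conjecture; we make no claim about that
definition. The use of partition posets to bound the number of inputs of an
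operation has a precedent in Barkan's work on $\infty$-operads \cite{Bar}.

\subsection{Outline}

Section~\ref{sec:top} collects the topological results that we quote, and
Section~\ref{sec:alg} defines Picard $n$-categories. In
Section~\ref{sec:exp} we show that freely adjoining an equivalent copy of a
cell is a categorical equivalence. Section~\ref{sec:nerve} uses this to
compare symmetric monoidal $\infty$-groupoids with $E_\infty$ spaces.
Section~\ref{sec:finite} constructs finite axiomatizations, and
Section~\ref{sec:main} assembles the main theorem and its companions.

\section{Topological background}\label{sec:top}

In this section we fix models for $E_\infty$ spaces and record three known
results.

A \emph{homotopy theory} is a category with a class of weak equivalences. A
functor preserving these is an \emph{equivalence of homotopy theories} if it
induces an equivalence of $\infty$-categorical localizations. If a full
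subcategory of a model category is closed under weak equivalences, then its
localization is the corresponding full subcategory of the localization
\cite{DK}.

\begin{notn}
Let $\bF$ be a skeleton of the category of finite sets and partially defined
maps, and let $1$ be the one-point set. A $\Gamma$-space is a functor
$Y\colon\bF\to\sSet$. It is \emph{special} if the Segal map
$Y(S)\to Y(1)^S$ is a weak equivalence for every $S$, including the empty
set. We give $\Gamma$-spaces the left Bousfield localization of the
projective model structure whose fibrant objects are special and objectwise
Kan. It presents the $\infty$-category $\Mon$ of $E_\infty$ spaces, with
$Y(1)$ as underlying space of a fibrant $Y$. The topological algebras over
the Barratt--Eccles operad $B\cO$, with fibrations and weak equivalences
created in spaces, also present $\Mon$ \cite{BM,MT}. The free $E_\infty$
space on $L$ is $\coprod_r(L^r)_{h\mathfrak S_r}$, and grouplike $E_\infty$
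spaces are equivalent to connective spectra, with the same homotopy groups
\cite{May,Seg}.
\end{notn}

Let $\cS$ be the model category of simplicial sets or of $\Gamma$-spaces.
Fix a set $J$ of trivial cofibrations, with finitely presentable domains,
that detects fibrant objects. For simplicial sets take the horn inclusions.
For $\Gamma$-spaces take the free horn inclusions, together with the pushout
products of $\pd\Delta^k\subset\Delta^k$ with the mapping cylinder
inclusions of the maps representing the Segal maps. Let $\cA$ be the
category of objects of $\cS$ with a chosen solution to every extension
problem against $J$.

\begin{thm}[{\cite[Section~2]{Nik}}]\label{thm:nik}
The category $\cA$ is a model category with fibrations and weak equivalences
created in $\cS$, and all of its objects are fibrant. The forgetful functor
$\cA\to\cS$ has a left adjoint whose unit is a trivial cofibration. More
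generally, if $Y\in\cA$ and $Y\to L$ is a monomorphism in $\cS$, then the
universal map $L\to L'$ making $Y\to L'$ a morphism of $\cA$ exists and is a
trivial cofibration.
\end{thm}

\begin{lem}\label{lem:ggn}
Let $\mathcal C\subseteq\Mon$ be a full subcategory closed under finite
products. A functor $\mathcal C\to\Mon$ that commutes, up to natural
equivalence, with taking underlying spaces is equivalent to the inclusion.
\end{lem}
\begin{proof}
Such a functor preserves finite products. Since $\mathcal C$ is preadditive,
product-preserving functors from $\mathcal C$ to $\Mon$ are equivalent, via
underlying spaces, to product-preserving functors from $\mathcal C$ to
spaces \cite[Corollary~2.5]{GGN}.
\end{proof}

Partition lattices are shellable, and shellability passes to rank-selected
subposets. This gives the following.

\begin{thm}[\cite{Bj}]\label{thm:partition}
Let $S$ be a finite set with $|S|>R\ge3$. The poset of partitions of $S$
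into at least $2$ and at most $R$ blocks has $(R-3)$-connected nerve.
\end{thm}

\section{Symmetric monoidal algebra in all dimensions}\label{sec:alg}

In this section we define symmetric coherators and Picard $n$-categories.
The only change from the definition of Grothendieck and Maltsiniotis
\cite{Mal,Ara} is that an operation may have several pasting diagrams as
inputs, each of which must be used exactly once.

\subsection{Coherators}

\begin{notn}
Let $\Gl$ be the category of globular sets, $D_j$ the $j$-globe, and
$\pd D_j$ its boundary, with $\pd D_0=\emptyset$. A \emph{$j$-boundary} in
$X$ is a map $\pd D_j\to X$; for $j>0$ this is a pair of parallel
$(j-1)$-cells. A \emph{filler} is an extension to $D_j$. We call $X$
\emph{contractible} if every boundary has a filler. A map is a \emph{trivial
fibration} if it has the right lifting property against all
$\pd D_j\to D_j$. A set $M$ is regarded as the globular set with $M$ in each
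dimension and identity source and target maps.

A \emph{globular sum} is a finite string of globes
$D_{i_1}\amalg_{D_{j_1}}\cdots\amalg_{D_{j_{l-1}}}D_{i_l}$, glued target to
source. It is built from its first vertex by pushouts of source maps
$D_j\to D_{j+1}$. An \emph{arity} $A$ is a finite disjoint union of globular
sums, and its \emph{width} is the cardinality of its set $\pi_0A$ of
components.
\end{notn}

\begin{defn}
A \emph{theory} $\Sigma$ consists of sets $\Sigma_0,\Sigma_1,\dots$ of
\emph{operations}. We define it together with its algebras by induction on
$d$, in such a way that commutative monoids are algebras. Let $F_{<d}$ be
the free algebra functor of $\Sigma_{<d}$, from globular sets. For an arity
$A$, the basis elements determine a morphism $F_{<d}A\to\N^{\pi_0A}$. A cell
is \emph{linear} if its image is $(1,\dots,1)$.

An operation $h\in\Sigma_d$ has an arity $A_h$ of dimension at most $d$, and
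a $d$-boundary $\pd h$ of linear cells in $F_{<d}A_h$. An \emph{algebra} $X$
assigns to each map $x\colon A_h\to X$ a filler $h(x)$ of the image of
$\pd h$ under $F_{<d}A_h\to X$. In a commutative monoid, $h(x)$ is the sum
of the values of $x$ on the components of $A_h$. Morphisms preserve all
operations strictly.
\end{defn}

The category $\Alg$ of algebras is finitarily monadic over $\Gl$, and so is
locally finitely presentable. We write $F$ for the free functor.

\begin{notn}
An algebra $Z$ is \emph{graded over} a finite set $S$ if it has a morphism
$Z\to\N^S$, called the degree. For $U\subseteq S$, let $Z_U$ be the globular
set of cells whose degree is the indicator function of $U$; we say that
these have degree $U$. We write $Z_\lin$ for $Z_S$, and $Z_1$ for it when
$S$ is a point. An arity $A$ gives an algebra $FA$ graded over $\pi_0A$.

A \emph{relative cell complex} is a transfinite composite of pushouts of the
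maps $F\pd D_j\to FD_j$. The attached cells are its \emph{generating cells}.
Retracts of relative cell complexes are \emph{cofibrations}. An algebra is a
\emph{cell complex}, respectively \emph{cofibrant}, if the map to it from
$F\emptyset$ is a relative cell complex, respectively a cofibration.
\end{notn}

\begin{defn}
Let $\Omega$ be $\N$, or $\{1\}$, or $\{0,\dots,R\}$ with $R\ge3$. A theory
is an \emph{$\Omega$-coherator} if all its operations have width in $\Omega$
and $(FA)_\lin$ is contractible for every arity $A$ with width in $\Omega$.
A \emph{symmetric coherator} is an $\N$-coherator. A \emph{Grothendieck
coherator} is a $\{1\}$-coherator with $\Sigma_0=\emptyset$.
\end{defn}

The third choice of $\Omega$ is needed only in Section~\ref{sec:finite}.

\begin{example}\label{ex:bicat}
The data of a symmetric monoidal bicategory are linear. The unit has empty
arity. The tensor product has arity $D_j\amalg D_j$ on $j$-cells, the
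braiding is a $1$-cell with arity two points, and the pentagonator is a
$2$-cell with arity four points. The axioms equate parallel linear
$2$-cells. On the other hand, the braiding $x\otimes x\to x\otimes x$ is not
linear in $x$, so nothing identifies it with the identity.
\end{example}

Let $\Alg_q\subseteq\Alg$ consist of the algebras in which every
$j$-boundary with $j>q$ has exactly one filler. For the next lemma compare
\cite{HL,OAI}.

\begin{lem}\label{lem:cosk}
Let $\Sigma$ be a theory and $q\ge0$.
\begin{enumerate}
\item The subcategory $\Alg_q$ is reflective, and the reflection
$X\to\cosk_qX$ is bijective in dimensions at most $q$.
\item A relative cell complex whose generating cells have dimension greater
than $q$ is bijective in dimensions at most $q$.
\item For a globular set $B$, the cells of $FB$ of dimension at most $q$
depend only on $\Sigma_{\le q}$ and the $q$-skeleton of $B$.
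\end{enumerate}
\end{lem}
\begin{proof}
Let $\cosk_qX$ be the globular set with the cells of $X$ through dimension
$q$ and unique fillers above. We interpret $\Sigma_d$ in it by induction on
$d$, so that $X\to\cosk_qX$ is a morphism. If $d\le q$, every input lifts
uniquely to $X$ and we use the operation of $X$. If $d>q$, we use the unique
filler. The same two cases give the universal property in (i). The functor
$\cosk_q$ inverts the maps in (ii). Finally, $\Alg_q$ does not depend on the
operations of dimension greater than $q$, and a map from $B$ to one of its
objects is determined freely by the $q$-skeleton. This proves (iii).
\end{proof}

\begin{rmk}\label{rmk:exist}
Every arity $A$ contains an arity $A'$ of the same width and of dimension at
most $d$ that has all the cells of $A$ below dimension $d$, namely its
$d$-dimensional source. By (iii), every linear $d$-boundary in $FA$ comes
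from $FA'$. We therefore obtain an $\Omega$-coherator by taking for
$\Sigma_d$ all linear $d$-boundaries whose arity has dimension at most $d$
and width in $\Omega$. The coherators of \cite{Ara} are presented by towers
that need not be ordered by dimension. The argument for (iii) allows one to
reorder them, so they are our Grothendieck coherators.
\end{rmk}

From now on $\Sigma$ is an $\Omega$-coherator.

\begin{lem}\label{lem:support}
If $0\in\Omega$, $A$ is an arity, and $A'\subseteq A$ is the union of the
components in $U\subseteq\pi_0A$, then $(FA)_U=(FA')_\lin$.
\end{lem}
\begin{proof}
Sending the other components to the identities on some object gives a
retraction of $FA'\to FA$, so this map is injective. Its image, together
with the cells whose degree is not supported in $U$, is then a subalgebra
containing $A$. Hence it is all of $FA$.
\end{proof}

\subsection{Algebras from coglobular objects}

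Let $\cN$ be a cocomplete category with a functor $M\mapsto M$ from
commutative monoids. A \emph{frame} is a colimit-preserving functor
$K\colon\Gl\to\cN$, with right adjoint $K^*=\Hom(KD_\bullet,-)$, together
with a natural isomorphism $K^*M\cong M$. The map $A\to\N^{\pi_0A}$
transposes to $KA\to\N^{\pi_0A}$, so the cells of $K^*KA$ have degrees. A
\emph{lift} of $K$ is a natural algebra structure on $K^*Y$ that is the
standard one on each $M$. By the Yoneda lemma, it amounts to linear cells
$c_h\colon KD_d\to KA_h$ with the required boundaries. The functor $F$ is a
lifted frame in $\Alg$.

\begin{lem}\label{lem:frame}
\
\begin{enumerate}
\item If $(K^*KA)_\lin$ is contractible for all arities with width in
$\Omega$, then $K$ has a lift.
\item Let $K^0\to C\leftarrow K^1$ be maps of frames in $\Alg$, or in
$\Alg_q$ with $q\ge1$, where $K^0$ and $K^1$ are lifted. Put
\[
Q_d=K^0D_d\amalg_{K^0\pd D_d}C\pd D_d\amalg_{K^1\pd D_d}K^1D_d .
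\]
Suppose that for each $d$ one of the following holds.
\begin{itemize}
\item The three frames, and the two lifts, agree through dimension $d$.
\item The map $Q_d\to CD_d$ is a relative cell complex. If it has a
generating cell of degree $k$, then the part of $CA_h$ of degree
$(k,\dots,k)$ is contractible for all $h\in\Sigma_d$.
\end{itemize}
Then $C$ has a lift for which both projections $C^*Y\to(K^\ep)^*Y$ are
morphisms.
\end{enumerate}
\end{lem}
\begin{proof}
We interpret $h\in\Sigma_d$, assuming $\Sigma_{<d}$ has been interpreted. In
(i), the morphism $F_{<d}A_h\to K^*KA_h$ preserves degrees. It thus carries
$\pd h$ to a linear boundary, and we take a linear filler as $c_h$.

In the first case of (ii), use the cell $c_h$ of $K^0$. In the second case,
$\pd h$ gives a map $C\pd D_d\to CA_h$, and the two lifts give maps
$K^\ep D_d\to K^\ep A_h\to CA_h$. These agree on $K^\ep\pd D_d$ because the
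projections preserve $\Sigma_{<d}$. They define a map $Q_d\to CA_h$ that
sends degree $k$ to degree $(k,\dots,k)$. Extend it over $CD_d$ one
generating cell at a time.
\end{proof}

\subsection{Picard $n$-categories and their equivalences}

\begin{defn}
A morphism $f\colon X\to Y$ is a \emph{(categorical) equivalence} if, for
each $j$-boundary $b$ in $X$ and each filler $y$ of $fb$, there are a filler
$x$ of $b$ and a $(j+1)$-cell $fx\to y$.
\end{defn}

Thus an equivalence is essentially surjective at every level. Apply
Lemma~\ref{lem:frame}(i) to the frame $F$ and some Grothendieck coherator.
This gives every algebra, and every part $Z_U$ of a graded algebra, a
natural structure of Grothendieck $\infty$-groupoid. In particular these
have identities, composites, inverses and homotopy groups.

\begin{thm}[{\cite[Section~4, in particular Theorem~4.18]{Ara}}]\label{thm:ara}
A morphism of Grothendieck $\infty$-groupoids is an equivalence if and only
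if it induces a bijection on $\pi_0$ and isomorphisms on all homotopy groups
at all objects. For $j\ge2$, the groups $\pi_{j-1}$ vanish if and only if
every $j$-boundary has a filler.
\end{thm}

Hence equivalences satisfy 2-out-of-3. They include the trivial fibrations
and are closed under retracts and transfinite composition. A graded
equivalence preserves and reflects the existence of fillers for all
$j$-boundaries in $Z_U$, for each $j$.

\begin{defn}\label{defn:pic}
An algebra $X$ is an \emph{$n$-groupoid} if, for all $j\ge n$, the source
and target maps $X_{j+1}\to X_j$ are equal and bijective. Equivalently, $X$
is an $n$-globular set with the operations $\Sigma_{\le n}$ such that, for
each $h\in\Sigma_{n+1}$, the two $n$-cells of $\pd h$ agree on all inputs.
Every algebra is an $\infty$-groupoid.

For a symmetric coherator we speak of \emph{symmetric monoidal
$n$-groupoids}. Such an $X$ is a \emph{Picard $n$-category} if every object
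is invertible, that is, if the commutative monoid $\pi_0X$ is a group. These
form the full subcategory $\Pic^n\subseteq\Alg$.
\end{defn}

For example, $\Pic^0$ is the category of abelian groups. Call an algebra an
\emph{$n$-type} if every $j$-boundary with $j\ge n+2$ has a filler. Let
$\tau_nX$ be obtained from $X$ by identifying $n$-cells that are joined by
an $(n+1)$-cell and keeping only identities above dimension $n$. Put
$\tau_\infty=\id$.

\begin{lem}\label{lem:trunc}
The globular set $\tau_nX$ is naturally an $n$-groupoid, and $X\to\tau_nX$
is a morphism. It is a trivial fibration if $X$ is an $n$-type.
\end{lem}
\begin{proof}
Identities, inverses and composites show that we are dividing by an
equivalence relation. Let $h\in\Sigma_n$, let $a$ be an $n$-cell of $A_h$,
and glue $D_{n+1}$ to $A_h$ along $a$. The result is an arity of the same
width. The two values of $h$, at the source and at the target of the new
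cell, are linear, and parallel by Lemma~\ref{lem:cosk}. So they are joined
by a cell. Changing one input at a time, we see that $\Sigma_{\le n}$
descends to $\tau_nX$. Representatives and their identities give a globular
section of $X\to\tau_nX$, so every input lifts to $X$. Hence the equations
$\Sigma_{n+1}$ hold. The last claim is immediate from the definitions.
\end{proof}

\section{Cylinders and expansions}\label{sec:exp}

In this section we prove the homotopy invariance on which the later
comparisons depend.

\begin{defn}
A \emph{$j$-expansion} is a pushout of the source map $FD_j\to FD_{j+1}$. It
adjoins a cell $a'$ parallel to a given $j$-cell $a$, and a cell $a\to a'$.
A map is \emph{$k$-anodyne} if it is a retract of a transfinite composite of
$j$-expansions with $j\ge k$. \emph{Anodyne} means $0$-anodyne.
\end{defn}

Since algebras have identity cells, every anodyne map has a retraction.

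\begin{thm}\label{thm:exp}
For every $\Omega$-coherator, an anodyne map with cofibrant source is an
equivalence.
\end{thm}

For Grothendieck coherators this is the conjecture of \cite{Hen} proved in
\cite{OAI}. We take the plan of the proof from \cite{OAI}: pass to $\Alg_q$,
descend on the dimension of the expansion, and use cylinders that fix the
lower cells. Our cylinders have a middle face, which reduces the necessary
contractibility statements to arities. The following notion keeps track of
degrees.

\begin{defn}
Let $\cU$ be a set of subsets of $S$. A \emph{$\cU$-resolution} is a cell
complex $Z$, graded over $S$, whose generating cells have degrees in $\cU$,
and such that $Z_U$ is contractible for all $U\in\cU$. When $S$ is a point
and $\cU=\{S\}$, we call $Z$ a \emph{$1$-resolution}.
\end{defn}

\subsection{Partial cylinders}

Fix $q\ge1$. In this subsection, free algebras, colimits and cell complexes
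are formed in $\Alg_q$. Commutative monoids belong to $\Alg_q$, and
$(FA)_\lin$ is still contractible. Let $(E_k)$ be the assertion that all
$j$-expansions of cell complexes with $j\ge k$ are equivalences. It implies
that $k$-anodyne maps out of cell complexes are equivalences.

\begin{lem}\label{lem:split}
Assume $(E_k)$. Let $Z\to Z'$ be a graded relative cell complex between
$\cU$-resolutions, whose generating cells have degrees in $\cU$ and
dimensions at least $k$. Then it is $k$-anodyne.
\end{lem}
\begin{proof}
Factor it as a composite of expansions $Z\to W$ of dimensions at least $k$,
followed by a map $p$ that lifts against $D_j\to D_{j+1}$ for $j\ge k$. By
$(E_k)$, $W_U$ is contractible for $U\in\cU$. Let $b$ be a $j$-boundary in
$W_U$ with $j\ge k$, and let $y\in Z'_U$ fill $pb$. Choose a filler $x$ of
$b$ in $W_U$ and a cell $px\to y$, and lift that cell starting at $x$. Its
target fills $b$ and lies over $y$. Thus $p$ has a section under $Z$, and
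$Z\to Z'$ is a retract of $Z\to W$.
\end{proof}

\begin{prop}\label{prop:cyl}
Let $0\le m\le q$ and assume $(E_{m+1})$. There is a lifted frame $C$ in
$\Alg_q$, with two maps $F\to C$, such that:
\begin{enumerate}
\item $CD_j=FD_j$ for $j<m$, and $CD_m=FD_{m+1}$, where the two maps are the
source and target;
\item $Q_{m+1}\to CD_{m+1}$ is a relative cell complex with generating cells
of degree $1$; and
\item $P=C^*$ takes values in $\Alg_q$, and the projections
$p_0,p_1\colon PY\to Y$ are morphisms and trivial fibrations.
\end{enumerate}
\end{prop}
\begin{proof}
For $\ep\in\{0,\frac12,1\}$ and a globular set $B$, define $\Lambda^\ep B$
as follows. Replace each $m$-cell $a$ by two parallel cells $a^0,a^1$ and an
$(m+1)$-cell $w_a\colon a^0\to a^1$. Keep all other cells, and attach an
$(m+1)$-cell $a\to b$ of $B$ as
\[
a^0\to b^0\quad(\ep=0),\qquad a^1\to b^0\quad(\ep=\tfrac12),\qquad
a^1\to b^1\quad(\ep=1).
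\]
These functors preserve colimits and agree on globular sets of dimension at
most $m$. There are natural inclusions $B\to\Lambda^0B$ and
$B\to\Lambda^1B$. If $A$ is an arity, then $\Lambda^{1/2}A$ is an arity of
the same width, because each string $a\to b\to\cdots$ of $m$-cells becomes
the string $a^0\to a^1\to b^0\to b^1\to\cdots$.

We claim that each $F\Lambda^\ep D_j$ is a $1$-resolution. If $j\le m$ or
$\ep=\frac12$, then $\Lambda^\ep D_j$ is a globular sum. Otherwise it
becomes a globular sum $\bar B$ on replacing one cell $w=w_a$ by a cell
$\bar w$ in the opposite direction. Choose a linear inverse $v$ of $\bar w$
in the free algebra on the globe of $\bar w$. Let $Z$ be the
$(m+1)$-expansion of $F\bar B$ that adjoins $w$ and $e\colon v\to w$. Then
$Z_1$ is contractible by $(E_{m+1})$. The evident map
$F\Lambda^\ep D_j\to Z$ has a graded retraction: send $\bar w$ to a linear
inverse of $w$, and send $e$ to a filler, both in the free algebra on the
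globe of $w$. This proves the claim.

We construct $C$, with natural maps $F\Lambda^\ep\to C$, by induction on
dimension. For $j\le m$ put $CD_j=F\Lambda^\ep D_j$. For $j>m$, attach to
$C\pd D_j$ the top cells of all three $\Lambda^\ep D_j$. Then attach cells
of degree $1$ and dimension greater than $j$ until every boundary of degree
$1$ and dimension greater than $j$ has a filler. The result is $CD_j$. Put
\[
L_j^\ep=C\pd D_j\amalg_{F\Lambda^\ep\pd D_j}F\Lambda^\ep D_j .
\]
We show by induction on $j$ that $CD_j$ is a $1$-resolution and
$L_j^\ep\to CD_j$ is $(m+1)$-anodyne. This is clear for $j\le m$. For $j>m$,
the map $F\Lambda^\ep\pd D_j\to C\pd D_j$ is a composite of pushouts of the
earlier maps $L^\ep_i\to CD_i$. Hence $F\Lambda^\ep D_j\to L_j^\ep$ is
$(m+1)$-anodyne, and $L_j^\ep$ is a $1$-resolution. By Lemma~\ref{lem:cosk},
$L_j^\ep$ and $CD_j$ have the same cells below dimension $j$. So the
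remaining boundaries of degree $1$ in $CD_j$ also have fillers. Now
Lemma~\ref{lem:split} applies.

A morphism from a $1$-resolution to a commutative monoid $M$ is determined
by its constant value in degree $1$, and every value occurs. Thus $C$ is a
frame. For an arity $A$ with width in $\Omega$, the map
$F\Lambda^{1/2}A\to CA$ is $(m+1)$-anodyne, so $(CA)_\lin$ is contractible.
Lemma~\ref{lem:frame}(ii), applied to the maps $F\to F\Lambda^\ep\to C$ for
$\ep=0,1$, gives the lift. Its first case holds for $d<m$ and its second for
$d\ge m$.

Statements (i) and (ii) hold by construction. For $j>q$ we have
$C\pd D_j=CD_j$ in $\Alg_q$, so $PY\in\Alg_q$. Finally, $p_\ep$ is a trivial
fibration provided that each map $C\pd D_j\amalg_{F\pd D_j}FD_j\to CD_j$ has
a retraction. This map is an isomorphism for $j<m$, the source or target map
of $FD_{m+1}$ for $j=m$, and the anodyne map $L^\ep_j\to CD_j$ for $j>m$.
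\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
In $\Alg_q$, expansions of dimension greater than $q$ are isomorphisms, so
$(E_{q+1})$ holds. We show that $(E_{m+1})$ implies $(E_m)$. Let
$i\colon X\to X^+$ be an $m$-expansion of a cell complex, adjoining
$e\colon a\to a'$. Choose a section $\sigma\colon X\to PX$ of $p_1$. The
$m$-cell $\sigma(a)$ is an $(m+1)$-cell $w\colon c\to a$ of $X$, where
$c=p_0\sigma(a)$.

Let $B$ be the globular sum formed by the composable pair $(w,e)$. In
$(FB)_1$ choose a composite $w'\colon c\to a'$ and an identity $1_c$. The
two $m$-cylinders $w,w'$ and the two ends $1_c,e$ define a graded map
$Q_{m+1}\to FB$. It extends over $CD_{m+1}$, because $(FB)_1$ is
contractible. Composing with $FB\to X^+$ gives an $(m+1)$-cell of $PX^+$
with source $Pi(\sigma(a))$ and with projections $1_c$ and $e$.

Sending $e$ to this cell extends $Pi\circ\sigma$ to a morphism
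$H\colon X^+\to PX^+$. We have $p_1H=\id$ and $p_0H=ig$, where
$g\colon X^+\to X$ is given by $gi=p_0\sigma$ and $g(e)=1_c$. By 2-out-of-3,
both $gi$ and $ig$ are equivalences. Now let $b$ be a boundary in $X$, and
let $y$ fill $ib$. Since $gi$ is an equivalence, there are a filler $x$ of
$b$ and a cell $gi(x)\to g(y)$. Its image is a cell $ig(ix)\to ig(y)$. Since
$ig$ is an equivalence, there is a cell $ix\to y$. Thus $i$ is an
equivalence.

We have proved $(E_0)$ in every $\Alg_q$. The functor $\cosk_q$ preserves
cell complexes and expansions, and the condition on $j$-boundaries in the
definition of an equivalence involves only cells of dimension at most $j+1$.
So $(E_0)$ holds in $\Alg$. The theorem follows by taking transfinite
composites and retracts.
\end{proof}

\subsection{Consequences for resolutions}

We return to $\Alg$, where Lemma~\ref{lem:split} now holds with $k=0$, by
the same proof.

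\begin{cor}\label{cor:res}
\
\begin{enumerate}
\item A cofibration with cofibrant source that is an equivalence is anodyne.
\item A functor sending anodyne maps between cofibrant algebras to weak
equivalences sends all equivalences between cofibrant algebras to weak
equivalences.
\item There is a graded map between any two $\cU$-resolutions, and every
such map is an equivalence.
\item If $Z$ receives a graded equivalence from $FS$, then
$\Hom(Z,M)=\Hom(\N^S,M)=M^S$ for every commutative monoid $M$.
\end{enumerate}
\end{cor}
\begin{proof}
For (i), factor the map as in Lemma~\ref{lem:split}. The second factor $p$
is an equivalence by 2-out-of-3. The lifting argument in that lemma shows
that $p$ is a trivial fibration, and the retract argument applies. Statement
(ii) is Ken Brown's lemma: factor $Z\amalg Z'\to Z'$ as a cofibration
followed by a trivial fibration, and apply (i) to both inclusions.

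In (iii), a map is constructed one generating cell at a time. Given
$f\colon Z\to Z'$, attach cells with degrees in $\cU$ to $Z\amalg Z'$, over
$Z'$, to obtain $W\to Z'$ that is a trivial fibration in each degree
$U\in\cU$. Then $W$ is a $\cU$-resolution. Both inclusions into $W$ are
anodyne by Lemma~\ref{lem:split}, so $f$ is an equivalence. For (iv), a
morphism to $M$ is constant on components, so it is determined by its
restriction to $FS$. Every restriction occurs, by way of the degree.
\end{proof}

\section{Nerves and fundamental groupoids}\label{sec:nerve}

In this section we construct functors in both directions between algebras
and $E_\infty$ spaces, and show that they are inverse equivalences.

If $\Omega=\N$, put $\bI=\bF$ and call every subset of a finite set
\emph{admissible}. Otherwise, let $\bI$ have the single object $1$ and no
other morphism than the identity, and call only the whole set admissible.
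Let $\cS=\sSet^{\bI}$, with the model structure of Section~\ref{sec:top}. In
this section a \emph{resolution} is a resolution for the admissible subsets.
By Lemma~\ref{lem:support}, $FS$ is a resolution for $S\in\bI$, and $FD_j$
is a resolution over the point.

\subsection{The nerve}

A partial map $f\colon S'\to S$ induces a homomorphism $\N^S\to\N^{S'}$ that
takes degree $U$ to degree $f^{-1}U$. Consider the category of functors
$\bI^{\mathrm{op}}\to\Alg$ over $S\mapsto\N^S$. It has a weak factorization
system generated by the free attachments of cells of admissible degree. A
free cell of degree $U$ at $S$ contributes one cell of degree $f^{-1}U$ at
$S'$ for each $f\colon S'\to S$. Apply the associated Reedy factorization to
the map from the initial to the terminal cosimplicial object. Extending by
colimits, we obtain functors
\[
G_S\colon\sSet\to\Alg/\N^S,
\]
contravariant in $S\in\bI$. They take monomorphisms to relative cell
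complexes with generating cells of admissible degree, and each
$G_S\Delta^k$ is a resolution.

\begin{defn}
The \emph{nerve} of an algebra $X$ is the object $NX\in\cS$ given by
$NX(S)_k=\Hom(G_S\Delta^k,X)$.
\end{defn}

\begin{prop}\label{prop:nerve}
The functors $G_S$ take trivial cofibrations to anodyne maps. Every $NX$ is
fibrant. For a commutative monoid $M$, the nerve $NM$ is the discrete object
$S\mapsto M^S$.
\end{prop}
\begin{proof}
A $k$-dimensional horn is built from a vertex by filling horns of lower
dimension. The inclusion of a vertex in $\Delta^k$ goes to an equivalence,
by Corollary~\ref{cor:res}(iii). By induction on $k$, 2-out-of-3 and
Corollary~\ref{cor:res}(i), horn inclusions go to anodyne maps. This proves
the first claim, and shows that $NX(S)$ is Kan.

The Segal map is induced by $\coprod_{s\in S}G_1\to G_S$. The coproduct of
the equivalences $F1\to G_1\Delta^k$ is an equivalence by
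Corollary~\ref{cor:res}(ii). Its composite with the map to $G_S\Delta^k$ is
a graded map of resolutions out of $FS$. Hence
$\coprod_SG_1\Delta^k\to G_S\Delta^k$ is an equivalence.

It remains to show that an objectwise equivalence $Z\to Z'$ of Reedy
cofibrant cosimplicial algebras induces a weak equivalence on $\Hom(-,X)$.
By Ken Brown's factorization we may assume that it is a Reedy cofibration.
If its relative latching maps below level $k$ are anodyne, then so is
$Z(\pd\Delta^k)\to Z'(\pd\Delta^k)$. The $k$th relative latching map is then
anodyne, by 2-out-of-3 and Corollary~\ref{cor:res}(i). All these maps have
retractions, so $\Hom(Z',X)\to\Hom(Z,X)$ is a trivial Kan fibration. The
last claim is Corollary~\ref{cor:res}(iv).
\end{proof}

Define a colimit-preserving functor $\bD\colon\Gl\to\sSet$ inductively, by
letting $\bD D_j$ be the cone on $\bD\pd D_j$. This pair realizes to a ball
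and its boundary sphere. Hence, for Kan complexes $L$, the globular set
$\bD^*L$ has the same components as $L$, and all its $j$-boundaries have
fillers exactly when all $(j-1)$-spheres in $L$ are null-homotopic. A map of
Kan complexes is a weak equivalence exactly when its image under $\bD^*$
satisfies the lifting condition defining equivalences.

The functor $K=G_1\bD$ has right adjoint $K^*X=\bD^*(NX(1))$. Each $KD_j$ is
a resolution by Proposition~\ref{prop:nerve}, so $K$ is a frame in $\Alg$.

\begin{prop}\label{prop:span}
There are maps of frames $F\to C\leftarrow K$ inducing trivial fibrations of
globular sets
\[
X\longleftarrow C^*X\longrightarrow\bD^*(NX(1)).
\]
For every lift of $K$, there is a lift of $C$ making both maps morphisms.
\end{prop}
\begin{proof}
Put $K^0=F$ and $K^1=K$. Inductively, obtain a resolution $CD_j$ from the
algebra $Q_j$ of Lemma~\ref{lem:frame} by attaching cells of admissible
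degree. Put $L^\ep_j=C\pd D_j\amalg_{K^\ep\pd D_j}K^\ep D_j$. If the maps
$L^\ep_i\to CD_i$ are anodyne for $i<j$, then $K^\ep D_j\to L_j^\ep$ is
anodyne, so $L_j^\ep$ is a resolution. By Lemma~\ref{lem:split},
$L_j^\ep\to CD_j$ is anodyne. These maps have retractions, which gives the
two trivial fibrations.

For an arity $A$ with width in $\Omega$, the map $FA\to CA$ is anodyne. So
$(CA)_\lin$ is contractible, and so is $(CA)_\emptyset$ when $\Omega=\N$.
Apply Lemma~\ref{lem:frame}(ii).
\end{proof}

\subsection{The comparison with $E_\infty$ spaces}

In this subsection $\Omega$ is $\N$ or $\{1\}$. Let $\cN$ be the category
$\cA$ of Theorem~\ref{thm:nik} or, if $\Omega=\N$, the category of
$B\cO$-algebras. Write $uY$ for the underlying Kan complex of $Y\in\cN$,
which is $Y(1)$ or the singular complex. The functor $u$ has a left adjoint
$T$, which is a left Quillen functor. A commutative monoid is a discrete
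object of $\cN$; in $\cA$ its fillers are unique.

The functor $T\bD$ is a frame in $\cN$. Let $A$ be an arity with width in
$\Omega$. If $\Omega=\N$, then $uT\bD A$ is the free $E_\infty$ space on
$\bD A$. Its linear part is equivalent to the product of the components of
$\bD A$, which is contractible. If $\Omega=\{1\}$, then $uT\bD A$ is itself
contractible. Lemma~\ref{lem:frame}(i) thus gives a \emph{fundamental
groupoid} functor
\[
\Pi\colon\cN\to\Alg,\qquad \Pi Y=\bD^*uY .
\]
It preserves and reflects equivalences. Applying it to $Y\to\pi_0Y$ shows
that $\pi_0\Pi Y=\pi_0Y$, as monoids when $\Omega=\N$.

We also lift $N$ to $\cA$. It has a left adjoint $G\colon\cS\to\Alg$. For
$j\colon L\to L'$ in $J$, the unit $L\to NGL$ extends over $L'$, since $NGL$
is fibrant. In other words $Gj$ has a retraction. A choice of these
retractions gives natural fillers in every $NX$.

\begin{thm}\label{thm:compare}
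The functors $N\colon\Alg\to\cA$ and $\Pi\colon\cN\to\Alg$ are equivalences
of homotopy theories. More precisely:
\begin{enumerate}
\item for $\cN=\cA$, there is a natural span of trivial fibrations
$X\leftarrow C^*X\to\Pi NX$ in $\Alg$;
\item $uN\Pi$ is joined to $u$ by a natural zigzag of weak equivalences
between representable functors; and
\item $N\Pi$ induces the identity of $\Mon$ if $\Omega=\N$, and of the
$\infty$-category of spaces if $\Omega=\{1\}$.
\end{enumerate}
\end{thm}
\begin{proof}
The composite $\Pi N$ is a lift of the frame $K$, so (i) is
Proposition~\ref{prop:span}. It follows that $f$ is an equivalence if and
only if $\Pi Nf$ is one, and hence if and only if $Nf$ is one.

By the adjoint lifting theorem, $\Pi$ has a left adjoint $|{-}|$, with
$|FB|=T\bD B$. It preserves cofibrations and sends anodyne maps to trivial
cofibrations. By Corollary~\ref{cor:res}(ii), it preserves equivalences
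between cofibrant algebras. Thus $|G_1\Delta^\bullet|$ and
$T\Delta^\bullet$ are both cosimplicial resolutions, in the model category
$\cN$, of objects weakly equivalent to $T\Delta^0$. They are therefore
joined by a zigzag of weak equivalences of cosimplicial resolutions. Mapping
this zigzag into a fibrant object gives weak equivalences
\cite[Chapter~16]{Hir}, and all objects of $\cN$ are fibrant. Since the two
resolutions represent $uN\Pi$ and $u$, we obtain (ii).

Statement (iii) follows from (ii), using Lemma~\ref{lem:ggn} when
$\Omega=\N$. On localizations, $N$ has a left inverse by (i) and a right
inverse by (iii). So $N$ is an equivalence, and then so is $\Pi$ by (iii).
\end{proof}

\section{Finite axiomatizations}\label{sec:finite}

The coherators of Remark~\ref{rmk:exist} have infinitely many operations in
each dimension. In this section we show that this can be avoided.

\begin{thm}\label{thm:finite}
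There are a symmetric coherator and a Grothendieck coherator for which every
$\Sigma_d$ is finite.
\end{thm}

We first bound the widths that are needed, and then show that each width
needs only finitely many equations.

\subsection{Bounding the width}

\begin{lem}\label{lem:terms}
In a cell complex $Z$, each cell is either a generating cell or equal to
$h(x)$ for a unique pair $(h,x)$, and not both. Every subalgebra
$Z'\subseteq Z$ is a cell complex, whose generating cells are its cells not
of the form $h(x)$ with $x\colon A_h\to Z'$. If $Z'$ is generated by a
globular subset $B$, then these cells lie in $B$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:cosk}, an object of $\Alg_d$ is an object of $\Alg_{d-1}$
together with an algebra for a many-sorted signature with no equations. The
sorts are the $d$-boundaries. The function symbols are the pairs of an
operation $h\in\Sigma_d$ and a map from the $(d-1)$-skeleton of $A_h$, and
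their arguments are indexed by the $d$-cells of $A_h$. (For $d=0$ there is
one sort and no lower data.) Again by Lemma~\ref{lem:cosk}, we may attach
the generating cells of $Z$ in order of dimension. Comparing universal
properties shows that the $d$-cells of $Z$ form the term algebra on the
generating $d$-cells. Conversely, if the $d$-cells of an algebra form a term
algebra for every $d$, then attaching the free generators in order of
dimension builds a cell complex that maps bijectively to it.

An algebra for such a signature is a term algebra exactly when its function
symbols are injective with disjoint images and the relation of being an
argument is well founded. These conditions pass to $Z'$. Finally, call a
cell of $Z'$ good if it lies in $B$ or is the value of an operation of $Z'$.
The good cells all of whose faces are good form a subalgebra containing $B$,
since the faces of $h(x)$ are images of cells of $FA_h$. So all cells of
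$Z'$ are good.
\end{proof}

\begin{prop}\label{prop:width}
Let $\Sigma$ be a $\{0,\dots,R\}$-coherator and let $A$ be an arity of any
width. Then every linear $j$-boundary in $FA$ with $j\le R-2$ has a linear
filler.
\end{prop}
\begin{proof}
There is an anodyne map $F(\pi_0A)\to FA$, so we may assume that $A$ is a
finite set $S$. We use induction on $|S|$, and may assume $|S|>R$. Let $\cU$
be the set of nonempty proper subsets of $S$. By induction and
Lemma~\ref{lem:support}, we can enlarge $FS$ to a $\cU$-resolution $Z$ using
generating cells of dimension at least $R-1$. This does not change the cells
of dimension at most $R-2$, so it suffices to fill the boundaries in $Z_S$.

By Lemma~\ref{lem:terms}, each cell of $Z_S$ is uniquely of the form $h(x)$.
The nonzero degrees of the components of $x$ partition $S$ into at most $R$
blocks. Call this partition the \emph{type} of the cell. Since no generating
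cell has degree $\emptyset$, induction on terms shows that $Z_\emptyset$
lies in every subalgebra. Let $\cP$ be the poset of
Theorem~\ref{thm:partition}, with $\pi'\le\pi$ when $\pi$ refines $\pi'$.

For $\pi\in\cP$, let $Z^\pi\subseteq Z$ be the subalgebra generated by those
$Z_U$ for which $U\in\cU$ is a union of blocks of $\pi$. It is graded over
the set $\pi$ of blocks. By Lemma~\ref{lem:terms}, it is a resolution for
the nonempty proper subsets of $\pi$. So is the free algebra $F\pi$ on the
set of blocks, because $2\le|\pi|\le R$. By Corollary~\ref{cor:res}(iii),
$(Z^\pi)_S$ is equivalent to $(F\pi)_\lin$, and is thus contractible.

Let $W$ and $W^\pi$ be the subalgebras generated by $Z_S$ and $(Z^\pi)_S$.
All their degrees are multiples of the indicator function of $S$, so they
are graded over a point, with $W_1=Z_S$ and $W^\pi_1=(Z^\pi)_S$. They are
cell complexes by Lemma~\ref{lem:terms}. A cell $h(x)$ of $W^\pi_1$ has its
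input $x$ in $Z^\pi$, and this input lies in $W^\pi$ exactly when the type
has one block. Moreover, a cell of type $\pi'\in\cP$ lies in $Z^\pi$ exactly
when $\pi'\le\pi$. Thus the generating cells of $W^\pi$ are the cells with
type in $\cP_{\le\pi}$. Likewise those of $W$ are the cells with type in
$\cP$. It follows that $\pi\mapsto W^\pi$ is a diagram of $1$-resolutions,
built from free cells of degree $1$, with colimit $W$.

The diagram $\pi\mapsto G_1(B\cP_{\le\pi})$, where $B$ denotes the nerve of
a poset, is also a diagram of $1$-resolutions built from free cells of
degree $1$. Its colimit is $Y=G_1(B\cP)$. Attach free cells of degree $1$ to
the coproduct of the two diagrams to obtain a third diagram of
$1$-resolutions. The proof of Lemma~\ref{lem:split}, applied to diagrams,
shows that both inclusions are retracts of composites of free expansions.
Taking colimits gives graded anodyne maps $W\to V\leftarrow Y$. So it
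suffices to fill the boundaries in $Y_1$.

Put $n=R-3$ and $X=\tau_nY$. By Proposition~\ref{prop:span}, the Kan complex
$NX(1)$ is $n$-truncated. Since $B\cP$ is $n$-connected, the map
$B\cP\to NX(1)$ adjoint to $Y\to X$ extends over the cone on $B\cP$. Hence
$Y\to X$ factors through a graded map from $Y$ to a $1$-resolution. Every
boundary in $Y_1$ therefore has a filler in $\tau_nY$. For $j$-boundaries
with $1\le j\le n+1$, this gives a filler in $Y_1$. Finally, $Y_1$ is
nonempty.
\end{proof}

\subsection{Finitely many equations in each width}

Fix $n<\infty$. An \emph{$n$-structure} is an $n$-globular set, extended by
identities, with the operations $\Sigma_{\le n}$. A \emph{linear equation}
is a pair of parallel linear $n$-cells of $FA$, for an arity $A$ of
dimension at most $n+1$. It holds in an $n$-structure $X$ if the two cells
agree on every input $A\to X$. By contractibility, the $n$-groupoids are the
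$n$-structures that satisfy all linear equations with width in $\Omega$.

\begin{prop}\label{prop:compact}
If $\Omega$ and $\Sigma_{\le n}$ are finite, then finitely many linear
equations imply all those with width in $\Omega$.
\end{prop}
\begin{proof}
It suffices to treat one width $r\in\Omega$. Let $|S|=r$, and let $U$ range
over the subsets of $S$ with $|U|\in\Omega$. We construct a structure of
based paths whose existence is a first-order condition.

Define colimit-preserving functors $\Phi_U$ from $\Gl$ to algebras under
$FS$, with natural maps $B\to(\Phi_UB)_U$, as follows. Inductively,
$\Phi_U\pd D_j$ is obtained from $FS$ by finitely many expansions, so its
part of degree $U$ is contractible. Choose a filler $c$ of degree $U$ for
the boundary $\pd D_j\to\Phi_U\pd D_j$. When $j=0$ and $U=\{s\}$, take
$c=s$. Let $\Phi_UD_j$ be the expansion that adjoins a cell $c\to v$, and
let $D_j\to\Phi_UD_j$ pick out $v$.

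For an algebra $X$ under $FS$, put $P_U=\Hom_{FS/}(\Phi_UD_\bullet,X)$, with
the projection $p\colon P_U\to X$ given by $v$. Put
$P=X\amalg\coprod_UP_U$, and extend $p$ by the identity on $X$. We interpret
$\Sigma_{\le n}$ in $P$, naturally in $X$ and by induction on dimension, so
that $p$ is a morphism. Let $h\in\Sigma_d$, with components $A_i$ of $A_h$,
and let $y\colon A_h\to P$.

Suppose that each $A_i$ lands in some $P_{U_i}$, with the $U_i$ pairwise
disjoint, and let $U$ be their union. Then $h(y)$ is to lie in $P_U$. In all
other cases put $h(y)=h(py)$, in the summand $X$. These rules add the labels
of the summands, so by linearity $\pd h$ evaluates in the required summand.
In the disjoint case, the universal input lives in the coproduct $\Phi$
under $FS$ of the algebras $\Phi_{U_i}A_i$, and we need a map
$\Phi_UD_d\to\Phi$ under $FS$. On $\Phi_U\pd D_d$ it is prescribed by
$\pd h$. It preserves degrees there by Corollary~\ref{cor:res}(iv). We send
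$v$ to $h(py)$, which has degree $U$ and is parallel to the image of $c$.
The cell $c\to v$ then has an image, because $FS\to\Phi$ is anodyne.

Now let $X$ be an $n$-groupoid with a map $x\colon S\to X$. The $j$-cells of
$P_U$ with a given boundary correspond to the $(j+1)$-cells of $X$ with a
given source. For $j\ge n$ there is exactly one. So $P$ is an $n$-structure,
and it has the following properties.
\begin{itemize}
\item[(a)] The map $p$ is a morphism, and the operations take inputs with
pairwise disjoint labels $U_i$ to the summand labeled by their union.
\item[(b)] Parallel $n$-cells of each $P_U$ are equal.
\item[(c)] Each $P_{\{s\}}$ has an object over $x(s)$, and each $P_U\to X$
lifts against the source maps $D_j\to D_{j+1}$ for $j<n$.
\end{itemize}
To see the lifting property, observe that
$\Phi_UD_j\amalg_{FD_j}FD_{j+1}\to\Phi_UD_{j+1}$ attaches two cells of
degree $U$. Its source is anodyne under $FS$, so it has a retraction.

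Each $\Phi_UD_j$ is a finite cell complex. A cell of $P_U$ of dimension at
most $n$ is therefore a tuple of cells of $X$, of bounded length, satisfying
finitely many equations between terms. The entries correspond to generating
cells of dimension at most $n$, and the equations to those of dimension
$n+1$. By Lemma~\ref{lem:terms}, the faces, the map $p$ and the finitely
many operations of $P$ are given by terms in $\Sigma_{\le n}$. Consider the
assertion that, for all $x$, these formulas define an $n$-structure
satisfying (a)--(c). It is a single first-order sentence about
$n$-structures. We have shown that it follows from the linear equations with
width in $\Omega$. By the compactness theorem, it follows from finitely many
of them.

Conversely, let an $n$-structure $X$ satisfy this sentence, and let
$y\colon A\to X$ be an input with $\pi_0A=S$. Let $x(s)$ be the image of the
first vertex of the component $s$. By (c), that component lifts to
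$P_{\{s\}}$. By (a), two parallel linear $n$-cells of $FA$ evaluate on this
lift to parallel cells of $P_S$, and by (b) these are equal. Applying $p$
shows that every linear equation of width $r$ holds in $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
We treat the symmetric case. Let $\Sigma_0$ consist of a unit and a binary
tensor product. Suppose that $\Sigma_{\le n}$ is finite and that, for all
arities, every linear $j$-boundary with $j\le n$ has a linear filler. Choose
$R\ge n+3$ bounding the widths in $\Sigma_{\le n}$. As in
Remark~\ref{rmk:exist}, extend $\Sigma_{\le n}$ to a
$\{0,\dots,R\}$-coherator by operations of dimension greater than $n$. By
Proposition~\ref{prop:width}, its $n$-groupoids satisfy the linear equations
of all widths. By Proposition~\ref{prop:compact}, there is thus a finite set
$\mathcal E$ of linear equations that implies all of them.

Discard this auxiliary coherator. Let $\Sigma_{n+1}$ consist of a filler for
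each member of $\mathcal E$, together with the finitely many operations used
in the proof of Lemma~\ref{lem:trunc}. These are identities on $n$-cells,
inverses and composites of $(n+1)$-cells, and one operation for each
$h\in\Sigma_n$ and each $n$-cell of $A_h$. For the theory $\Sigma_{\le n+1}$,
that proof shows that $\tau_nFA$ is an $n$-structure satisfying
$\mathcal E$. So it satisfies every linear equation. Evaluating on
$A\to\tau_nFA$ shows that parallel linear $n$-cells of $FA$ are joined by a
cell when $A$ has dimension at most $n+1$. By Remark~\ref{rmk:exist}, the
same holds for all $A$. This completes the induction, since later operations
do not change the lower cells.

For a Grothendieck coherator, start from $\Sigma_0=\emptyset$ and use
$\Omega=\{1\}$ throughout. Proposition~\ref{prop:width} is not needed.
\end{proof}

\section{Proof of the stable homotopy hypothesis}\label{sec:main}

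We can now prove the main theorem.

\begin{thm}\label{thm:main}
For every symmetric coherator and every $0\le n\le\infty$, there is an
equivalence of homotopy theories
\[
(\Pic^n,\ \text{categorical equivalences})\ \simeq\
(\Sp_0^n,\ \text{stable equivalences}).
\]
It comes from an equivalence $\tau_n\Pi$ from $n$-truncated $B\cO$-algebras
to symmetric monoidal $n$-groupoids, by restriction to grouplike algebras.
The coherator can be chosen so that, for every finite $n$, symmetric
monoidal $n$-groupoids are defined by finitely many operations and finitely
many equations.
\end{thm}
\begin{proof}
By Lemma~\ref{lem:trunc}, the inclusion of the $n$-groupoids in the algebras
that are $n$-types is an equivalence of homotopy theories, with inverse
$\tau_n$. It preserves $\pi_0$.

An algebra $\Pi Y$ is an $n$-type exactly when $Y$ is $n$-truncated, and
$\pi_0\Pi Y=\pi_0Y$. The span in Theorem~\ref{thm:compare}(i) consists of
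equivalences. So $N$, $\Pi$ and this span all restrict to $n$-truncated
objects, and further to those whose monoid of components is a group. By
Theorem~\ref{thm:compare}(iii), $N\Pi$ remains an equivalence on these full
subcategories. As before, $N$ has both a left and a right inverse there, so
$N$ and $\Pi$ restrict to equivalences. Grouplike $n$-truncated $E_\infty$
spaces are equivalent to stable $n$-types. The last assertion is
Theorem~\ref{thm:finite}, read with Definition~\ref{defn:pic}.
\end{proof}

We turn to stabilization. For a Grothendieck coherator, a \emph{pointed}
algebra is one with a morphism from the terminal algebra $*$. For $k\ge1$, a
\emph{$k$-tuply groupal $n$-groupoid} is a pointed $(n+k)$-groupoid with
exactly one cell in each dimension below $k$. Morphisms preserve the point.
Without a point, coherence cells on the degenerate cells would give extra
distinguished elements, as observed by Cheng and Gurski \cite{CG}.

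\begin{thm}\label{thm:stab}
For every Grothendieck coherator, every finite $n$ and every $k\ge1$, the
homotopy theory of $k$-tuply groupal $n$-groupoids is equivalent to that of
pointed $(k-1)$-connected $(n+k)$-types. For $k\ge n+2$, it is therefore
equivalent to that of Picard $n$-categories.
\end{thm}
\begin{proof}
By the last part of Theorem~\ref{thm:nik}, the forgetful functor from
$*/\cA$ to pointed simplicial sets has a left adjoint whose unit is a weak
equivalence. So it is an equivalence of homotopy theories. The functors $N$,
$\Pi$ and $C^*$, and those in Theorem~\ref{thm:compare}(ii), are
representable and hence preserve terminal objects. Both zigzags of that
theorem therefore pass to pointed objects. They restrict to show that
pointed $(k-1)$-connected $(n+k)$-types are equivalent to the pointed
algebras $X$ in which all $j$-boundaries with $j\le k$ or $j\ge n+k+2$ have
fillers. Every $k$-tuply groupal $n$-groupoid is such an algebra.

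For such an $X$, let $EX=X\times_{\cosk_{k-1}X}*$. This is the subalgebra of
cells that agree with the base cells below dimension $k$. The inclusion
$EX\to X$ is an equivalence. Indeed, for $j\ge k$, a filler in $X$ of a
$j$-boundary in $EX$ already lies in $EX$. For $j<k$, it is joined to the
base cell, since $(j+1)$-boundaries in $X$ have fillers. By
Lemma~\ref{lem:trunc}, we obtain a natural zigzag of equivalences
\[
X\longleftarrow EX\longrightarrow\tau_{n+k}EX
\]
ending at a $k$-tuply groupal $n$-groupoid. If $X$ is one, so is $EX$. This
proves the first statement. The second follows from the Freudenthal
suspension theorem and Theorem~\ref{thm:main}.
\end{proof}

Finally, we compare the case $n=2$ with \cite{GJO}. For any symmetric
coherator, contractibility lets us choose linear cells for the data of a
symmetric monoidal bicategory, as in Example~\ref{ex:bicat}. The axioms then
hold in every $2$-groupoid. This defines a forgetful functor $V$ from
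$\Pic^2$ to the category of Picard bicategories and strict functors. It
sends equivalences to biequivalences.

\begin{prop}\label{prop:dim2}
The functor $V$ is an equivalence of homotopy theories.
\end{prop}
\begin{proof}
By the main theorem of \cite{GJO} and its proof, $K$-theory is an
equivalence from Picard bicategories to stable $2$-types, and the underlying
space of the $K$-theory spectrum is naturally the classifying space. Let $Y$
be a grouplike $2$-truncated $B\cO$-algebra. Since $B\cO(1)$ is a point, the
underlying bicategory of $V\tau_2\Pi Y$ is the usual fundamental bigroupoid
of $Y$, for some choice of parametrizations. Contractibility of simplices
gives a natural map from the singular complex of $Y$ to the nerve of this
bigroupoid. It is an isomorphism on $\pi_0$, $\pi_1$ and $\pi_2$, and the
nerve of a bigroupoid is a $2$-type \cite{Dus}. Hence the composite of
$V\tau_2\Pi$ with $K$-theory preserves underlying spaces. By
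Lemma~\ref{lem:ggn} it is an equivalence. Since $\tau_2\Pi$ and $K$-theory
are equivalences, so is $V$.
\end{proof}

\begin{thebibliography}{MOPSV}

\bibitem[Ara]{Ara} D.~Ara, \emph{On the homotopy theory of Grothendieck
$\infty$-groupoids}, J. Pure Appl. Algebra 217 (2013).

\bibitem[BD]{BD} J.~C. Baez and J.~Dolan, \emph{Higher-dimensional algebra
and topological quantum field theory}, J. Math. Phys. 36 (1995).

\bibitem[Bar]{Bar} S.~Barkan, \emph{Arity approximation of
$\infty$-operads}, arXiv:2207.07200.

\bibitem[Bat]{Bat} M.~Batanin, \emph{An operadic proof of Baez--Dolan
stabilization hypothesis}, Proc. Amer. Math. Soc. 145 (2017).

\bibitem[BM]{BM} C.~Berger and I.~Moerdijk, \emph{Axiomatic homotopy theory
for operads}, Comment. Math. Helv. 78 (2003).

\bibitem[Bj\"o]{Bj} A.~Bj\"orner, \emph{Shellable and Cohen--Macaulay
partially ordered sets}, Trans. Amer. Math. Soc. 260 (1980).

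\bibitem[CG]{CG} E.~Cheng and N.~Gurski, \emph{The periodic table of
$n$-categories for low dimensions I: degenerate categories and degenerate
bicategories}, Contemp. Math. 431 (2007).

\bibitem[Dus]{Dus} J.~W. Duskin, \emph{Simplicial matrices and the nerves of
weak $n$-categories I: nerves of bicategories}, Theory Appl. Categ. 9
(2002).

\bibitem[DK]{DK} W.~G. Dwyer and D.~M. Kan, \emph{Function complexes in
homotopical algebra}, Topology 19 (1980).

\bibitem[GGN]{GGN} D.~Gepner, M.~Groth and T.~Nikolaus, \emph{Universality
of multiplicative infinite loop space machines}, Algebr. Geom. Topol. 15
(2015).

\bibitem[GH]{GH} D.~Gepner and R.~Haugseng, \emph{Enriched
$\infty$-categories via non-symmetric $\infty$-operads}, Adv. Math. 279
(2015).

\bibitem[GJO]{GJO} N.~Gurski, N.~Johnson and A.~M. Osorno, \emph{The
2-dimensional stable homotopy hypothesis}, J. Pure Appl. Algebra 223 (2019);
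arXiv:1712.07218.

\bibitem[Hen]{Hen} S.~Henry, \emph{Algebraic models of homotopy types and
the homotopy hypothesis}, arXiv:1609.04622.

\bibitem[HL]{HL} S.~Henry and E.~Lanari, \emph{On the homotopy hypothesis in
dimension 3}, arXiv:1905.05625.

\bibitem[Hir]{Hir} P.~S. Hirschhorn, \emph{Model categories and their
localizations}, Math. Surveys Monogr. 99, Amer. Math. Soc., 2003.

\bibitem[JO]{JO} N.~Johnson and A.~M. Osorno, \emph{Modeling stable
one-types}, Theory Appl. Categ. 26 (2012).

\bibitem[Mal]{Mal} G.~Maltsiniotis, \emph{Grothendieck $\infty$-groupoids,
and still another definition of $\infty$-categories}, arXiv:1009.2331.

\bibitem[May]{May} J.~P. May, \emph{$E_\infty$ spaces, group completions,
and permutative categories}, London Math. Soc. Lecture Note Ser. 11 (1974).

\bibitem[MT]{MT} J.~P. May and R.~Thomason, \emph{The uniqueness of infinite
loop space machines}, Topology 17 (1978).

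\bibitem[MOPSV]{MOPSV} L.~Moser, V.~Ozornova, S.~Paoli, M.~Sarazola and
P.~Verdugo, \emph{Stable homotopy hypothesis in the Tamsamani model},
Topology Appl. 316 (2022); arXiv:2001.05577.

\bibitem[Nik]{Nik} T.~Nikolaus, \emph{Algebraic models for higher
categories}, Indag. Math. 21 (2011); arXiv:1003.1342.

\bibitem[OAI]{OAI} OpenAI, \emph{The Grothendieck homotopy hypothesis via
elementary expansions}, preprint, September 24, 2026,
\texttt{github.com/openai/math}.

\bibitem[Seg]{Seg} G.~Segal, \emph{Categories and cohomology theories},
Topology 13 (1974).

\bibitem[Sim]{Sim} C.~Simpson, \emph{On the Breen--Baez--Dolan stabilization
hypothesis for Tamsamani's weak $n$-categories}, arXiv:math/9810058.

\bibitem[Tay]{Tay} J.~Taylor, \emph{Algebraic coherators, controlled
theories, and Grothendieck realizations}, arXiv:2607.28540.

\end{thebibliography}

\end{document}
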